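\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cores}{cores}

\title[Families with many irrational degenerate fibres]{Rational points in families with many irrational degenerate fibres}
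\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study pencils of varieties over a number field with arbitrarily many non-split fibres over points of degree at most three. When the degrees are at most two and the Loughran--Smeets exponent is less than $1/2$, we find the order of magnitude of the number of everywhere locally soluble fibres. We also show that the Hasse principle and weak approximation pass from the fibres to the total space. Cubic points are allowed under a further density condition. We give applications to norm equations, conic bundles and zero-loci of Brauer group elements.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given a family of varieties over a number field $F$, one would like to know whether some member has a rational point, whether infinitely many do, and how often this happens. We consider these questions for families over the projective line. By a \emph{fibration} we mean a dominant morphism $\pi:Y\to\PP^1_F$, with $Y$ smooth and proper, whose generic fibre is geometrically integral. Let $H$ be the usual anticanonical height, so that $\PP^1(F)$ has $\asymp B$ points of height at most $B$. Put
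\begin{align*}
N(\pi,B)&=\#\{t\in\PP^1(F):H(t)\le B,\ Y_t(F)\ne\emptyset\},\\
N_\loc(\pi,B)&=\#\{t\in\PP^1(F):H(t)\le B,\ Y_t(\mathbf A_F)\ne\emptyset\}.
\end{align*}
Serre \cite{Ser90} bounded such functions from above for conic bundles, and asked whether his bounds are sharp. Loughran \cite{Lou18} proved asymptotic formulae for families of Brauer--Severi varieties over anisotropic tori, and proposed that in general $N_\loc$ is governed by the non-split fibres.

This was made precise by Loughran and Smeets. For a closed point $m\in\PP^1_F$, let $G_m$ be the group of a finite Galois extension of $F(m)$ over which all geometric components of $Y_m$ are defined. Let $C_m\subset G_m$ consist of the elements which fix no component of multiplicity one, and let $\overline C_m$ be its image in the abelianisation $G_m^\ab$. The numbers
$$\kappa_m=\frac{|C_m|}{|G_m|},\qquad \kappa_m^\ab=\frac{|\overline C_m|}{|G_m^\ab|},\qquad \Delta(\pi)=\sum_m\kappa_m$$
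do not depend on the chosen extensions. By \cite[Thm.~1.2]{LS16}, every fibration satisfies
\begin{equation}\label{eq:LS}
N_\loc(\pi,B)\ll \frac{B}{(\log B)^{\Delta(\pi)}}.
\end{equation}
This is conjectured to be sharp if some smooth fibre is everywhere locally soluble and every fibre has a component of multiplicity one.

The conjecture is known when $\Delta(\pi)=0$ \cite{LS16}. Over $\QQ$ it is known when all non-split fibres lie over rational points \cite{LM24}, and for conic bundles whose non-split locus has degree at most three \cite{Sof16}. The situation for the Hasse principle is similar. Additive combinatorics handles any number of non-split fibres over rational points \cite{BMS14,BM17,HW16}, and Achenjang and Woo \cite{AW26} have recently added one fibre over an imaginary quadratic point. Other results require the non-split locus to have small degree (see \cite{HWW22}), or concern random surfaces \cite{FS26}. As far as we know, no such theorem applies to all fibrations of a given shape while allowing an unbounded number of irrational points $m$ with $\kappa_m>0$.

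\subsection{Statement of results}
Our main result places no restriction on the number of these points, nor on the ground field.

\begin{theorem}\label{thm:count}
For each $0<\kappa<1/2$ there exists $\eta(\kappa)>0$ with the following property. Let $\pi:Y\to\PP^1_F$ be a fibration over a number field such that every $m$ with $\kappa_m>0$ has degree at most $3$, and
\begin{equation}\label{eq:hyp}
\Delta(\pi)\le\kappa,\qquad \sum_{\deg m=3}\kappa_m^\ab\le\eta(\kappa).
\end{equation}
If $Y(\mathbf A_F)\neq\emptyset$, then
$$N_\loc(\pi,B)\asymp\frac{B}{(\log B)^{\Delta(\pi)}},\quad\text{as }B\to\infty.$$
The same holds if, at finitely many places $w$, we require $t$ to lie in a given non-empty open subset of $\PP^1(F_w)$ contained in $\pi(Y(F_w))$.
\end{theorem}

If there are no cubic points, then \eqref{eq:hyp} just asks that $\Delta(\pi)<1/2$. We do not assume that an everywhere locally soluble fibre exists, so we also obtain a fibration theorem.

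\begin{theorem}\label{thm:WA}
Let $\pi$ be as in Theorem \ref{thm:count}, with $Y(\mathbf A_F)\ne\emptyset$. Suppose that $Y_t$ satisfies the Hasse principle and weak approximation for all but finitely many $t\in\PP^1(F)$. Then $Y(F)$ is dense in $Y(\mathbf A_F)$, and $N(\pi,B)\asymp B/(\log B)^{\Delta(\pi)}$.
\end{theorem}

It is not known whether a conic bundle surface with one rational point has a Zariski dense set of them. Each non-split fibre of a conic bundle has $\kappa_m=1/2$, so Theorem \ref{thm:count} does not apply directly. Its proof does give the following.

\begin{theorem}\label{thm:conic}
There is an absolute constant $C$ with the following property. Let $Y\to\PP^1_F$ be a conic bundle with $Y(\mathbf A_F)\neq\emptyset$, whose non-split fibres lie over $n$ closed points. Let $E/F$ be a Galois extension of $2$-power degree. Then $Y(E)$ is Zariski dense in either of the following cases.
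\begin{enumerate}
\item The $n$ points have degree at most $2$, and $[E:F]>4n$.
\item The $n$ points have degree at most $3$, $E/F$ is abelian, and $[E:F]\ge Cn$.
\end{enumerate}
\end{theorem}

Here $E$ may be linearly disjoint from the splitting field of the singular fibres. In that case $Y_E$ has the same configuration of non-split fibres as $Y$.

Over $F$ itself we can treat most Brauer classes of order two with given ramification. Let $m_1,\dots,m_n\in\mathbb A^1_F$ be distinct closed points, with residue fields $K_i=F(\theta_i)$, where $\theta_i$ is the class of $t$. By Faddeev's exact sequence, the elements of $(\Br F(t))[2]$ which are unramified away from the $m_i$ and vanish at infinity are the classes
$$b_{\mathbf a}=\sum_{i=1}^n\cores_{K_i/F}(a_i,t-\theta_i),\qquad a_i\in K_i^*/K_i^{*2},\quad \prod_{i=1}^n\Nm_{K_i/F}(a_i)\in F^{*2}.$$

\begin{theorem}\label{thm:Brauer}
Suppose that each $m_i$ has degree at most $3$. Let $A_i\subset K_i^*/K_i^{*2}$ be finite non-empty sets such that every $\mathbf a\in A_1\times\dots\times A_n$ satisfies the above norm condition. Then the proportion of such $\mathbf a$ for which $b_{\mathbf a}$ vanishes at only finitely many points of $\PP^1(F)$ is at most $C(n)\sum_i|A_i|^{-1}$, where $C(n)$ depends only on $n$.
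\end{theorem}

For a quadratic or cubic point the norm map on square classes has infinite kernel, so $A_i$ may be taken arbitrarily large.

The closest earlier work is that of Irving \cite{Irv17}. He proved the Hasse principle over $\QQ$ for a single irreducible cubic represented by certain norm forms, such as those of $\QQ(2^{1/\ell})$. We follow him in using a sieve of small dimension, and in controlling the largest prime factor through its cofactor. The lattice point estimates go back to Greaves and Daniel (see \cite{Dan99}). Two further points allow us to treat many fibres at once. We give each prime a size which depends on the degree of its fibre, so that one sieve deals with all the fibres. We also bound the contribution of the largest prime with an absolute constant, independent of the field, the fibres and the local conditions.

\subsection{An application}
The theorems apply to the following norm equations.

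\begin{corollary}\label{cor:norm}
Let $E=\QQ(c^{1/\ell})$ have prime degree $\ell$, and let $f\in\QQ[t]$ have $n\ge1$ distinct irreducible factors. Assume that these have degree at most $2$ and $\ell>4n+3$, or that they have degree at most $3$ and $\ell\ge Cn$, where $C$ is a suitable absolute constant. Then any smooth proper model of
$$\Nm_{E/\QQ}(x_1,\dots,x_\ell)=f(t)$$
satisfies the Hasse principle and weak approximation.
\end{corollary}

For another example, let $\ell$ be prime and consider the pencil of curves
$$f_0(t)x_0^\ell+f_1(t)x_1^\ell+f_2(t)x_2^\ell=0$$
over $\QQ$. Assume that $f=f_0f_1f_2$ is separable with $n$ irreducible factors, that the degrees of the $f_j$ agree modulo $\ell$, and that the total space is everywhere locally soluble. The fibre over a root of $f$ is a union of $\ell$ lines. Suppose, as is generically the case, that these are always permuted by the full affine group of $\mathbb F_\ell$. Then $\kappa_m=1/\ell$, and $\kappa^\ab_m=1/(\ell-1)$ if $\ell$ is odd. Hence
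$$N_\loc(\pi,B)\asymp \frac{B}{(\log B)^{n/\ell}}$$
if the factors have degree at most $2$ and $\ell>2n$, or degree at most $3$ and $\ell\ge Cn$.

\subsection{What remains open}
Our results fall short of a full answer to Serre's question. We obtain orders of magnitude rather than asymptotic formulae, and no sharp bound once $\Delta(\pi)\ge1/2$. In particular we do not reach the case $\ell=2$ of the last example, which is raised in \cite{Lou18}. Points of degree at least four are also excluded, as the values of the corresponding binary form may have two prime factors beyond the range of our sieve.

\subsection*{Outline of the paper}
In \S\ref{sec:sieve} we prove a level of distribution result and recall the sieve. In \S\ref{sec:primes} we prove our main analytic result, from which we deduce Theorems \ref{thm:count}--\ref{thm:conic} and Corollary \ref{cor:norm} in \S\ref{sec:fib}. Theorem \ref{thm:Brauer} is proved in \S\ref{sec:Brauer}.

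\subsection*{Notation}
We write $\OO$ for the ring of integers of $F$, $\nu=[F:\QQ]$, and $\Nm$ for the absolute norm of an ideal. The letter $\fp$ denotes a prime of $F$, and $\eps$ an arbitrarily small positive number. Implied constants may depend on $\eps$ and on all fixed data, unless we say otherwise. The rate of decay of an $o(1)$ may always depend on the fixed data.

\section{Lattice points and sieves}\label{sec:sieve}

\subsection{The set-up}\label{sec:setup}
Fix distinct closed points $m_1,\dots,m_n\in\mathbb A^1_F$ of degrees $d_i\le3$, with residue fields $K_i=F(\theta_i)$. After rescaling $t$, we may assume that the $\theta_i$ are integral. Let $P$ be the product of their minimal polynomials and let $d=\deg P$. Fix finite Galois extensions $L_i/K_i$ with groups $G_i$.

Let $S$ consist of the places of $F$ above a finite set of places of $\QQ$ containing $\infty$. We take $S$ so large that, for $\fp\notin S$, the polynomial $P$ is separable modulo $\fp$ and each $L_i/F$ is unramified at $\fp$, and also that
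\begin{equation}\label{eq:S}
\sum_{\fp\notin S}(d/\Nm\fp)^2\le1/4.
\end{equation}
Sums and products over $\fp$ will always omit $S$.

A \emph{relevant prime} is a prime $\fP$ of some $K_i$ which has degree one over some $\fp\notin S$. The index $i$ is regarded as part of $\fP$. Thus the relevant primes above $\fp$ correspond to the roots of $P$ modulo $\fp$. The \emph{size} of $\fP$ is
$$|\fP|=\begin{cases}\Nm\fP^2,&d_i=1,\\ \Nm\fP,&d_i>1.\end{cases}$$
A \emph{modulus} is a tuple $\fa=(\fa_1,\dots,\fa_n)$ of ideals composed of relevant primes, in which at most one prime above each $\fp$ occurs. We extend norm and size multiplicatively to moduli, and write $\fp\mid\fa$ if a prime above $\fp$ occurs in $\fa$. Put
$$g(\fa)=\frac1{\Nm\fa}\prod_{\fp\mid\fa}\Big(1+\frac1{\Nm\fp}\Big)^{-1}.$$

For $z=(u,v)\in\OO^2$ let $z_i=u-\theta_iv$. We say that $\fa$ \emph{divides} $z$ if $\fa_i\mid z_i$ for all $i$. Such $z$ form an $\OO$-submodule $\Lambda_\fa\subset\OO^2$ of index $\Nm\fa$. If $z\not\equiv0\bmod\fp$ and a prime of $K_i$ above $\fp\notin S$ divides $z_i$, then $\fp\nmid v$ and this prime is the relevant one corresponding to the root $u/v$. So at most one prime above $\fp$ divides such a $z$.

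Fix $z^0\in\OO^2$ with all $z^0_i\ne0$. Let $M$ be a positive integer whose prime factors are those below $S$, and let $\mathcal R\subset(F\otimes\mathbb R)^2$ be a compact box centred at $z^0$. For large $T$ put $X=T^{2\nu}$ and
$$\A=\{z\in\OO^2\cap T\mathcal R:\ z\equiv z^0\bmod M,\ \ z\not\equiv0\bmod\fp\text{ for all }\fp\notin S\}.$$
We take $M$ sufficiently divisible and $\mathcal R$ sufficiently small that the following hold for all $z\in\A$.
\begin{itemize}
\item The point $(u:v)$ lies in prescribed neighbourhoods of $(u^0:v^0)$ at all $w\in S$.
\item The ideal $u\OO+v\OO$ is independent of $z$, and $\max(|u|,|v|)\asymp T$ in every complex embedding of $F$.
\item Each $z_i/z_i^0$ is totally positive, and is a unit as close to $1$ as we wish at every finite place above $S$.
\end{itemize}
By the second property $H(u:v)\ll X$. Moreover two proportional elements of $\A$ differ by a unit with bounded conjugates, so
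\begin{equation}\label{eq:fibres}
\text{the map }\A\to\PP^1(F)\text{ has fibres of size }O(1).
\end{equation}
Let $\fz_i$ be the part of the ideal $(z_i)$ prime to $S$. We view $\fz_i$ and its divisors as moduli. As $\Nm\fz_i\ll X^{d_i/2}$, we have
\begin{equation}\label{eq:size}
|\fz_i|\ll X\ \text{ if }d_i\le2,\qquad |\fz_i|\ll X^{3/2}\ \text{ if }d_i=3.
\end{equation}
By the third property and Artin reciprocity,
\begin{equation}\label{eq:Artin}
\text{the Artin symbol }[\fz_i]\in G_i^\ab\text{ equals }[\fz_i^0]\text{ for all }z\in\A.
\end{equation}

\subsection{The level of distribution}
Write $\#(\A\cap\Lambda_\fa)=g(\fa)A+R(\fa)$, where
$$A=A_0\prod_\fp(1-\Nm\fp^{-2})\asymp X,\qquad A_0=\frac{\operatorname{vol}(T\mathcal R)}{\operatorname{covol}(M\OO^2)}.$$

\begin{lemma}\label{lem:level}
For $1\le D\le X^2$ we have
$$\sum_{|\fa|\le D}|R(\fa)|\ll X^{1+\eps}\big((D/X)^{1/2}+(D/X)^{1/(2\nu)}\big).$$
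\end{lemma}

\begin{proof}
Let $\Lambda\subset\OO^2$ be a submodule of index $I$ prime to $M$, with successive minima $\lambda_1,\dots,\lambda_{2\nu}$. Multiplying vectors by an integral basis of $\OO$ shows that $\lambda_1\asymp\lambda_\nu$ and $\lambda_{\nu+1}\asymp\lambda_{2\nu}$. Put $\mu(\Lambda)=(T/\lambda_1)^\nu$ and $\mu'=(T/\lambda_{2\nu})^\nu$, so that $\mu(\Lambda)\mu'\asymp X/I$ by Minkowski's theorem. The $z\in\Lambda$ with $z\equiv z^0\bmod M$ form a coset of $M\Lambda$. By Davenport's lemma, the number of these in $T\mathcal R$ is $A_0/I+O(\sum_{0\le j<2\nu}T^j/\lambda_1\cdots\lambda_j)$. If $\lambda_1\ll T$, this is
\begin{equation}\label{eq:count}
A_0/I+O\big(\mu(\Lambda)+\mu(\Lambda)^{1/\nu}(X/I)^{1-1/\nu}\big).
\end{equation}
If $\lambda_1/T$ is large then there are no such points, while $X/I\ll\mu(\Lambda)$. So \eqref{eq:count} always holds.

We detect the last condition defining $\A$ by M\"obius inversion over squarefree ideals $\fe$ of $\OO$ prime to $S$. We have $\Lambda_\fa\cap\fe\OO^2=\fe\Lambda_{\fa'}$, where $\fa'$ is obtained from $\fa$ by lowering by one the exponent of each of its primes above $\fe$. The index is $I=\Nm\fa'\,\Nm\fe^2\ge\Nm\fa\,\Nm\fe$, and the main terms sum over all $\fe$ to $g(\fa)A$. Only ideals with $\Nm\fe\ll X^{1/2}$ contribute points. The main terms of the others total $O(X^{1/2+\eps}/\Nm\fa)$, which is acceptable after summing over $\fa$.

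It remains to sum the errors in \eqref{eq:count} over $|\fa|\le D$ and $\Nm\fe\ll X^{1/2}$. The sum of $X/I$ is $O(X^{1+\eps})$. By H\"older's inequality it is therefore enough to prove that
\begin{equation}\label{eq:mu}
\sum_{\fa,\fe}\mu(\fe\Lambda_{\fa'})\ll X^{1/2+\eps}D^{1/2}.
\end{equation}
There is a non-zero element of $\fe^{-1}$ with all conjugates $O(\Nm\fe^{-1/\nu})$, so $\mu(\fe\Lambda_{\fa'})\ll\mu(\Lambda_{\fa'})/\Nm\fe$. Each pair $(\fa',\fe)$ arises from $O(X^\eps)$ moduli $\fa$. Thus \eqref{eq:mu} follows from the bound
$$\sum_{|\fa|\le D}\lambda_1(\Lambda_\fa)^{-\nu}\ll X^\eps D^{1/2}.$$
To prove this, sort the moduli by a shortest vector $z$ of $\Lambda_\fa$, which has $\|z\|\ll D^{1/(2\nu)}$. A vector with all $z_i\neq0$ is divisible by $O(X^\eps)$ moduli, and $\sum\|z\|^{-\nu}\ll D^{1/2}$. If $z_i=0$, then $i$ is unique and $d_i=1$. Our definition of size then gives $\Nm\fa_i\le D^{1/2}$, so $z$ is divisible by $O(X^\eps D^{1/2})$ of our moduli. These $z$ lie in finitely many lattices of rank $\nu$, on which $\sum\|z\|^{-\nu}\ll\log X$. This completes the proof.
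\end{proof}

\subsection{The $\beta$-sieve}
Consider a finite weighted set with subsets indexed by labels $p$. Suppose that each label has an integer size $|p|\ge2$, that each size occurs at most $2\nu$ times, and that we are given densities $0\le h(p)\le\min(1/2,L/|p|)$ with
$$\sum_{x\le|p|<x'}h(p)\le\kappa\log\frac{\log x'}{\log x}+\frac L{\log x},\qquad 2\le x<x'.$$
For a finite set $J$ of labels put $|J|=\prod_{p\in J}|p|$, and write the weight of the intersection of the corresponding subsets as $A'\prod_{p\in J}h(p)+r_J$. Let $\Sigma$ be the weight of the elements which lie in no subset with $|p|<y$.

\begin{theorem}[Rosser--Iwaniec]\label{thm:beta}
There are continuous functions $f_\kappa,F_\kappa$, tending to $1$ at infinity, and a number $\beta_\kappa\ge1$, such that for fixed $s>\beta_\kappa$ and $y\to\infty$ we have
$$(f_\kappa(s)-o(1))A'W-\sum_{|J|<y^s}|r_J|\le\Sigma\le(F_\kappa(s)+o(1))A'W+\sum_{|J|<y^s}|r_J|.$$
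Here $W=\prod_{|p|<y}(1-h(p))$, and the $o(1)$ depends only on $\kappa,s,L,\nu$. If $0<\kappa<1/2$, then $\beta_\kappa=1$ and $f_\kappa(s)\ge c_\kappa$ for all $s>1$, for some $c_\kappa>0$.
\end{theorem}

When the labels are rational primes, this is \cite[Thm.~11.13]{FI10}, with the properties of $f_\kappa$ and $F_\kappa$ given in that chapter (see also \cite{Iwa80}). To reduce to that case, replace the labels with $|p|<y$ by distinct rational primes in $[c|p|^3,2c|p|^3]$, where $c$ is large in terms of $\nu$. Then sift to $2cy^3$ with level $y^{3s}$.

For $\kappa\geq1$, fix an integer $s(\kappa)>\beta_\kappa$ at which $f_\kappa\ge1/2$ and $F_\kappa\le2$. We say that a set $\mathcal Q$ of relevant primes has \emph{dimension} $\delta$ if
$$\sum_{\fP\in\mathcal Q,\ \Nm\fP<x}\frac1{\Nm\fP}=\delta\log\log x+c_{\mathcal Q}+O(1/\log x)$$
for some constant $c_{\mathcal Q}$. By Chebotarev's theorem, the relevant primes of $K_i$ with Frobenius in a conjugacy-stable set $C\subset G_i$ have dimension $|C|/|G_i|$.

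\begin{lemma}\label{lem:FL}
Let $\mathcal Q$ have dimension at most $\kappa$, where $\kappa\ge1$, and let $y=X^{1/(10s(\kappa))}$. Put
$$h_\fp=\frac{\#\{\fP\in\mathcal Q\text{ above }\fp\}}{\Nm\fp+1},\qquad W_\fa=\prod_{\Nm\fp<y,\ \fp\nmid\fa}(1-h_\fp).$$
Let $\Sigma(\fa)$ count the $z\in\A\cap\Lambda_\fa$ divisible by no prime of $\mathcal Q$ above any $\fp\nmid\fa$ with $\Nm\fp<y$. Then for large $X$ we have
$$\tfrac13g(\fa)AW_\fa-\rho(\fa)\le\Sigma(\fa)\le3g(\fa)AW_\fa+\rho(\fa),$$
where $\rho(\fa)\ge0$ and $\sum_{|\fa|\le X^{7/9}}\rho(\fa)\ll X^{1-1/(100\nu)}$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:beta} to $\A\cap\Lambda_\fa$, with the $\fp\nmid\fa$ as labels of size $\Nm\fp$. Divisibility conditions by different primes above $\fp$ are mutually exclusive on $\A$. So the remainder is at most $\rho(\fa)=\sum_{\fd}|R(\fa\fd)|$, summed over squarefree moduli $\fd$ with $\Nm\fd<X^{1/10}$ which lie above primes $\fp\nmid\fa$. Here $|\fa\fd|\le X^{7/9+1/5}=X^{44/45}$, and each product occurs $O(X^\eps)$ times. Now use Lemma \ref{lem:level}.
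\end{proof}

\section{Avoiding a set of primes}\label{sec:primes}

Keep the notation of \S\ref{sec:setup}. Fix conjugacy-stable subsets $C_i\subset G_i$. Let $\kappa_i$ be the density of $C_i$, let $\kappa_i^\ab$ be the density of its image $\overline C_i\subset G_i^\ab$, and put $\Delta=\sum_i\kappa_i$. A relevant prime of $K_i$ is \emph{bad} if its Frobenius lies in $C_i$, and \emph{good} otherwise.

\begin{theorem}\label{thm:primes}
For each $0<\kappa<1/2$ there exists $\eta(\kappa)>0$, depending only on $\kappa$, with the following property. If $\Delta\le\kappa$ and $\sum_{d_i=3}\kappa_i^\ab\le\eta(\kappa)$, then $\gg X/(\log X)^\Delta$ elements of $\A$ are divisible by no bad prime.
\end{theorem}

Let $(\Nm\fp+1)a_\fp$ be the number of bad primes above $\fp$ with $d_i=1$, and let $(\Nm\fp+1)b_\fp$ be the number with $d_i>1$. By \eqref{eq:S} we have $a_\fp+b_\fp<1/2$, and
\begin{equation}\label{eq:V}
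V(x):=\prod_{\Nm\fp<x}(1-a_\fp-b_\fp)\sim c_V(\log x)^{-\Delta}
\end{equation}
for some $c_V>0$. Fix $0<\sigma\le1/10$, and let $\cS$ be the set of $z\in\A$ divisible by no bad prime of size less than $X^{1-\sigma}$.

\subsection{The small primes}

\begin{lemma}\label{lem:lower}
We have $\#\cS\ge(c_\kappa-o(1))AV(X)$.
\end{lemma}

\begin{proof}
Above one $\fp$ there are bad primes of two sizes, and divisibility by them is not independent. We correct this with auxiliary random variables. For $\Nm\fp<X$ let $\omega_\fp\in\{0,1\}$ be independent, equal to $1$ with probability $b_\fp/(1-a_\fp)$. We sift the pairs $(z,\omega)$ with $z\in\A$, weighted by the probability of $\omega$. To each $\fp$ attach two labels.
\begin{itemize}
\item The label $\fp'$ has size $\Nm\fp^2$ and density $a_\fp$. Its subset is given by the condition that a bad prime above $\fp$ with $d_i=1$ divides $z$.
\item The label $\fp''$ has size $\Nm\fp$ and density $b_\fp/(1-a_\fp)$. Its subset is given by the condition that a bad prime above $\fp$ with $d_i>1$ divides $z$, or that one with $d_i=1$ divides $z$ and $\omega_\fp=1$.
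\end{itemize}
These densities satisfy the hypotheses of Theorem \ref{thm:beta} with the given $\kappa$, since squaring the sizes changes $\log\log x$ by a constant.

Averaging over $\omega$, the weight attached to a set $J$ of labels is $\sum_\fa c(J,\fa)\#(\A\cap\Lambda_\fa)$. Here $\fa$ runs over products of one bad prime above each $\fp$ occurring in $J$, this prime having $d_i=1$ if $\fp'\in J$. The coefficient $c(J,\fa)$ is the product of $b_\fp/(1-a_\fp)$ over those $\fp''\in J$ for which the chosen prime has $d_i=1$. The identity
$$b_\fp+a_\fp\frac{b_\fp}{1-a_\fp}=\frac{b_\fp}{1-a_\fp}$$
shows that $\sum_\fa c(J,\fa)g(\fa)$ is the product of the densities of the labels in $J$. Hence $r_J=\sum_\fa c(J,\fa)R(\fa)$.

Let $D=X^{1-\sigma/2}$ and $|J|<D$. A prime $\fp$ contributes more to $|\fa|$ than to $|J|$ only if $\fp'\notin J$ and the chosen prime has $d_i=1$. The excess is then a factor $\Nm\fp$, while $c(J,\fa)$ acquires a factor at most $2d/\Nm\fp$. Therefore $|\fa|\le D^2$ and $c(J,\fa)\ll X^\eps\min(1,D/|\fa|)$. Each $\fa$ occurs for $O(X^\eps)$ sets $J$. A dyadic decomposition and Lemma \ref{lem:level} give
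$$\sum_{|J|<D}|r_J|\ll X^\eps\sum_{|\fa|\le D^2}\min(1,D/|\fa|)\,|R(\fa)|\ll X^{1-\sigma/(4\nu)+\eps}.$$
Apply Theorem \ref{thm:beta} with $y=X^{1-\sigma}$ and $y^s=D$, so that $s>1$. Every surviving pair has $z\in\cS$. Finally $W\ge V(X)$, because $(1-a_\fp)(1-b_\fp/(1-a_\fp))=1-a_\fp-b_\fp$.
\end{proof}

\subsection{The largest prime}
Put $\beta_i=2\sigma$ if $d_i\le2$, and $\beta_i=3/4$ if $d_i=3$.

\begin{lemma}\label{lem:last}
The number of $z\in\cS$ divisible by a bad prime of $K_i$ is at most
$$\big(C_0\beta_i^{1/2}\kappa_i^\ab+o(1)\big)AV(X),$$
where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
In this proof all implied constants are absolute. Write $\fz_i=\fm\fP$ with $\fP$ bad. As $z\in\cS$ we have $|\fP|\ge X^{1-\sigma}$, so \eqref{eq:size} gives $|\fm|\le X^{\beta_i}$ for large $X$. In particular $|\fm|<X^{1-\sigma}$, so every prime of $\fm$ is good. By \eqref{eq:Artin}, the symbol $[\fm]$ lies in $\Gamma=[\fz_i^0]\overline C_i^{-1}$, a subset of $G_i^\ab$ of density $\kappa_i^\ab$.

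Let $\mathcal Q$ consist of all bad primes together with the good primes of $K_i$. Its dimension is at most $2$. We use Lemma \ref{lem:FL} with $\kappa=2$, so that $\log y/\log X$ is an absolute constant. Since $\Nm\fP\ge y$, our $z$ is counted by $\Sigma(\fm)$. The number to be estimated is therefore at most
\begin{equation}\label{eq:cofactor}
3AW_1\sum_\fm g^*(\fm)+o(AV(X)),\qquad g^*(\fm)=g(\fm)\prod_{\fp\mid\fm}(1-h_\fp)^{-1}.
\end{equation}
The sum is over moduli $\fm$ composed of good primes of $K_i$, with $\Nm\fm\le X^{\beta_i}$ and $[\fm]\in\Gamma$.

Put $\tau=1/(\beta_i\log X)$. We majorise the condition on $\Nm\fm$ by the factor $e\,\Nm\fm^{-\tau}$, and detect $\Gamma$ by characters $\chi$ of $G_i^\ab$. This gives
$$\sum_\fm g^*(\fm)\le e\,\kappa_i^\ab\sum_\chi|\Phi(\chi)|,\qquad \Phi(\chi)=\sum_\fm\frac{g^*(\fm)\chi(\fm)}{\Nm\fm^\tau},$$
where the last sum is over all moduli composed of good primes of $K_i$. Let $\sum'$ denote a sum over these primes. The Euler factor of $\Phi(\chi)$ at $\fp$ is $1+\sum'_{\fP\mid\fp}\chi(\fP)\Nm\fP^{-1-\tau}+O(d^2/\Nm\fp^2)$. So by \eqref{eq:S},
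$$|\Phi(\chi)|\ll\exp\Big(\operatorname{Re}{\sum}'\chi(\fP)\Nm\fP^{-1-\tau}\Big).$$
If $\chi\ne1$, the good primes with $\chi(\fP)\ne1$ have density at least $1/2-\kappa_i>0$. Hence $\sum'(1-\operatorname{Re}\chi(\fP))\Nm\fP^{-1-\tau}\to\infty$, and we obtain
\begin{equation}\label{eq:Rankin}
\sum_\fm g^*(\fm)\ll(\kappa_i^\ab+o(1))\exp\Big({\sum}'\Nm\fP^{-1-\tau}\Big).
\end{equation}

On the other hand $1-h_\fp\le(1-a_\fp-b_\fp)(1-\sum'_{\fP\mid\fp}(\Nm\fP+1)^{-1})$. Using \eqref{eq:S} and \eqref{eq:V}, for large $X$ we get
\begin{equation}\label{eq:W}
W_1\ll V(X)\exp\Big(-{\sum_{\Nm\fP<y}}'\ \Nm\fP^{-1}\Big).
\end{equation}
The good primes of $K_i$ have dimension $1-\kappa_i$, so partial summation gives
$${\sum}'\Nm\fP^{-1-\tau}-{\sum_{\Nm\fP<y}}'\ \Nm\fP^{-1}=(1-\kappa_i)\Big(\log\frac{\beta_i\log X}{\log y}-\gamma\Big)+o(1),$$
where $\gamma$ is Euler's constant. Note that the constant depending on the set of primes has cancelled. Inserting \eqref{eq:Rankin} and \eqref{eq:W} into \eqref{eq:cofactor} proves the lemma, since $\beta_i^{1-\kappa_i}\le\beta_i^{1/2}$.
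\end{proof}

\subsection{Proof of Theorem \ref{thm:primes}}
Take $\eta(\kappa)=c_\kappa/(3C_0)$, and choose $\sigma$ so small that $C_0n(2\sigma)^{1/2}\le c_\kappa/3$. By Lemmas \ref{lem:lower} and \ref{lem:last}, at least $(c_\kappa/3-o(1))AV(X)$ elements of $\cS$ are divisible by no bad prime. The result follows from \eqref{eq:V}. \qed

\section{Counting functions associated to fibrations}\label{sec:fib}

Let $\pi:Y\to\PP^1_F$ be a fibration, and choose the coordinate so that the fibre at infinity is smooth. Let $m_1,\dots,m_n$ be the points with $\kappa_m>0$, which we assume have degree at most $3$. Take $G_i=G_{m_i}$ and $C_i=C_{m_i}$. The following criterion is standard (compare \cite{LS16}).

\begin{lemma}\label{lem:local}
Let $S$ be sufficiently large, $\fp\notin S$ and $z=(u,v)\not\equiv0\bmod\fp$. If no bad prime above $\fp$ divides $z$, then $Y_{(u:v)}(F_\fp)\ne\emptyset$.
\end{lemma}

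\begin{proof}
Spread out $\pi$ over the $S$-integers. For large $S$, the closures of the finitely many points $m$ with singular fibre are disjoint and \'etale, and the fibres away from them are smooth and geometrically integral. Along the closure of $m$, the geometric components of the smooth locus of the fibre correspond to the components of multiplicity one of $Y_m$, compatibly with the Galois action. If $(u:v)$ meets this closure modulo $\fp$, then Frobenius fixes one of these components, either by hypothesis or because $C_m=\emptyset$. So in every case the smooth locus of the reduction of $Y_{(u:v)}$ has a geometrically integral component. For large $S$ this has a point over the residue field by the Lang--Weil estimate, and the point lifts by Hensel's lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:count}}
The upper bound is \eqref{eq:LS}. Choose $S$ as in \S\ref{sec:setup} and Lemma \ref{lem:local}, containing the places at which an open set $U_w$ is prescribed. For the remaining $w\in S$, the set $Y(F_w)$ is non-empty, hence Zariski dense. Thus $\pi(Y(F_w))$ contains a non-empty open set $U_w$. By weak approximation on $\PP^1$, we may choose $z^0$, $M$ and $\mathcal R$ such that $(u:v)\in U_w$ for all $z\in\A$ and $w\in S$.

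By Lemma \ref{lem:local}, each $z$ counted in Theorem \ref{thm:primes} gives an everywhere locally soluble fibre. By \eqref{eq:fibres} we obtain $\gg X/(\log X)^{\Delta(\pi)}$ distinct points of height $O(X)$. Now take $X$ to be a small multiple of $B$. \qed

\subsection{Proof of Theorem \ref{thm:WA}}
We have $N(\pi,B)=N_\loc(\pi,B)+O(1)$, which gives the second claim. Let $y_w\in Y(F_w)$ be given for finitely many $w$. After moving these slightly, we may assume that $\pi$ is smooth at each of them. Then $\pi$ has a continuous section through $y_w$ on a neighbourhood $U_w$ of $\pi(y_w)$. Theorem \ref{thm:count} gives infinitely many $t$ which lie in every $U_w$ and have $Y_t(\mathbf A_F)\ne\emptyset$. Shrinking the $U_w$ and applying the hypothesis to such a fibre, we find a rational point as close as we wish to the $y_w$. \qed

\subsection{Proof of Theorem \ref{thm:conic}}
We apply Theorem \ref{thm:primes} to the same points $m_i$, but now with $L_i=K_iE$ and $C_i=\{1\}$. The degree $[K_i\cap E:F]$ is a power of $2$ which is at most $3$, so $\kappa_i\le2/[E:F]$. In case (1) this gives $\Delta<1/2$. In case (2) we have $\kappa_i^\ab=\kappa_i$, and the hypotheses hold with $\kappa=1/4$ if $C=\max(8,2/\eta(1/4))$.

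Choose the local conditions at $S$ as in the proof of Theorem \ref{thm:count}. We obtain infinitely many $t=(u:v)$ such that $Y_t$ is a smooth conic, soluble at all places of $S$, and every relevant prime dividing $z$ has non-trivial Frobenius in $G_i$. Let $\fp\notin S$. If no relevant prime above $\fp$ divides $z$, then $Y_t(F_\fp)\ne\emptyset$ by Lemma \ref{lem:local}. Otherwise, as relevant primes have degree one, the Frobenius of $\fp$ in $E/F$ is non-trivial. The local degrees of $E$ at $\fp$ are then even, and an extension of even degree of a local field splits every conic. Hence $Y_t$ has points over all completions of $E$, and so becomes isomorphic to $\PP^1$ over $E$. As there are infinitely many such $t$, the result follows. \qed

\subsection{Proof of Corollary \ref{cor:norm}}
The conclusion does not depend on the model. Choose a fibration $Y\to\PP^1$ which contains the part of the variety where $f(t)\ne0$. Its fibres over this open set contain torsors under the norm one torus of $E$, so $\kappa_m=0$ unless $m$ is a zero of $f$ or $m=\infty$.

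There is a section over $E$. Hence each $\ell$th root of $c$ determines a geometric component of multiplicity one of each fibre, compatibly with the Galois action. An element of $C_m$ therefore fixes no $\ell$th root of $c$, so it acts trivially on $\mu_\ell$. It follows that
$$\kappa_m\le\kappa_m^\ab\le\frac1{[\QQ(m)(\mu_\ell):\QQ(m)]}\le\frac{\deg m}{\ell-1}.$$
Thus $\Delta(\pi)\le(2n+1)/(\ell-1)<1/2$ in the first case, and \eqref{eq:hyp} holds in the second case if $C$ is large. The norm one torus of an extension of prime degree is retract rational \cite[Prop.~9.1]{CTS87}. Its torsors therefore satisfy the Hasse principle and weak approximation \cite{San81}, and Theorem \ref{thm:WA} applies. \qed

\section{Zero-loci of Brauer group elements}\label{sec:Brauer}

We finish with the proof of Theorem \ref{thm:Brauer}. In this section implied constants depend only on $n$, and $X$ is large in terms of all the data.

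By the projection formula and the norm condition, rescaling $t-\theta_i$ by a common element of $F^*$ does not change $b_{\mathbf a}$. So we may assume that the $\theta_i$ are integral, and we have
$$b_{\mathbf a}(u:v)=\sum_i\cores_{K_i/F}(a_i,z_i).$$
In \S\ref{sec:setup} take $L_i=K_i(\sqrt a:a\in A_i)$ and $z^0=(1,0)$. We may arrange that each $z_i$ is a square at all places above $S$. The elements $a\in A_i$ give distinct quadratic (or trivial) characters $\chi_a$ of $G_i$. Put
$$r_i(z)=\sum_{\fd\mid\fz_i}\chi_{a_i}(\fd)\ge0.$$
If $r_i(z)>0$, then every prime inert in $K_i(\sqrt{a_i})$ divides $\fz_i$ to an even power. Then $(a_i,z_i)$ vanishes locally everywhere, and hence vanishes. It is therefore enough to find many $z$ with $\prod_ir_i(z)>0$.

Apply Lemma \ref{lem:FL} with $\mathcal Q$ the set of all relevant primes, and $\kappa=n$. Let $\mathcal T$ be the set of $z\in\A$ divisible by no relevant prime of norm less than $y$. Then $\#\mathcal T\ge AW_1/4$, which tends to infinity. For $z\in\mathcal T$ each $\fz_i$ has $O(1)$ prime factors, so $r_i(z)\ll1$.

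By \eqref{eq:Artin} we have $\chi_{a_i}(\fz_i)=1$. Pairing $\fd$ with $\fz_i/\fd$ gives
$$r_i(z)=\sum_{\fd\mid\fz_i}w_i(\fd,z)\chi_{a_i}(\fd),$$
where $w_i(\fd,z)$ is $2$, $1$ or $0$ according as $\Nm\fd^2$ is less than, equal to or greater than $\Nm\fz_i$. Write this as $w_i(z)+r_i'(z)$, where $w_i(z)\in\{1,2\}$ is the term with $\fd=1$. Expanding one factor at a time, we find that
\begin{equation}\label{eq:expand}
\sum_{z\in\mathcal T}\prod_ir_i(z)\ge\#\mathcal T-\sum_i|E_i(\mathbf a)|,\qquad E_i(\mathbf a)=\sum_{z\in\mathcal T}r_i'(z)\prod_{j<i}w_j(z)\prod_{j>i}r_j(z).
\end{equation}

Fix $i$ and all $a_j$ with $j\ne i$. Sorting the divisors $\fd$ by their Artin symbols gives $E_i(\mathbf a)=\sum_{\xi\in G_i}c_\xi\chi_{a_i}(\xi)$, where $c_\xi$ does not depend on $a_i$ and
$$|c_\xi|\ll\sum_{[\fd]=\xi}\Sigma(\fd).$$
Here $\fd\neq1$ runs over moduli in $K_i$ with $O(1)$ prime factors, each of norm at least $y$. By \eqref{eq:size} we may also assume that $|\fd|\le X^{7/9}$. Chebotarev's theorem shows that the sum of $1/\Nm\fP$, over the primes with $y\le\Nm\fP\le X$ and any given Artin symbol, is $O(1/|G_i|)$. Summing over one prime factor of $\fd$ first, we obtain $\sum_{[\fd]=\xi}g(\fd)\ll1/|G_i|$. Since $W_\fd=W_1$, Lemma \ref{lem:FL} gives $|c_\xi|\ll\#\mathcal T/|G_i|$. By Parseval's identity,
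$$\sum_{a_i\in A_i}|E_i(\mathbf a)|^2\le|G_i|\sum_{\xi\in G_i}|c_\xi|^2\ll(\#\mathcal T)^2.$$
Hence $|E_i(\mathbf a)|>\#\mathcal T/(2n)$ for only $O(1)$ values of $a_i$.

For each large $X$, the left-hand side of \eqref{eq:expand} is therefore at least $\#\mathcal T/2$ for all $\mathbf a$ outside an exceptional set of proportion $O(\sum_i|A_i|^{-1})$. For such $\mathbf a$, the class $b_{\mathbf a}$ vanishes at $(u:v)$ for $\gg\#\mathcal T$ elements $z\in\mathcal T$. By \eqref{eq:fibres}, every $\mathbf a$ with finite zero-locus must lie in the exceptional set once $X$ is large enough. This completes the proof. \qed

\end{document}
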